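\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fo}{\mathfrak o}
\newcommand{\resk}{\mathfrak f}
\newcommand{\sG}{\mathsf G}
\newcommand{\sV}{\mathsf V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Irr}{Irr}
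\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nrd}{Nrd}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[Thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Supercuspidal representations of $G_2$\\ in residue characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct and classify the irreducible supercuspidal representations of $G_2$ over every nonarchimedean local field of residue characteristic two. Those of positive depth form three families. The first comes from tame elliptic tori. The second comes from the two forms of $\SO_4$, by an isomorphism of Hecke algebras. The third comes from stable vectors, and extends the epipelagic representations of Reeder--Yu to higher depth. In each family we determine when two inputs give the same representation.
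\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a split reductive group over a nonarchimedean local field $k$ of residue characteristic $p$. The supercuspidal representations of $G(k)$ of depth zero are known for all $p$ (\cite{MP}, \cite{Morris}). If $p$ does not divide the order of the Weyl group, Yu's construction gives all the others (\cite{Yu}, \cite{Fintzen}). For exceptional groups and small $p$, the known explicit constructions give only part of the answer. The simple supercuspidals of \cite{GR} and the epipelagic representations of \cite{RY} exist for every $p$, and Romano determined when two inputs for the latter construction are equivalent (\cite{Romano}). Further examples of small depth appear in \cite{Gastineau} and \cite{Fam}. Yu's construction has been extended to $p=2$ in \cite{FS} and \cite{Takaya}, but its input is still a sequence of tame twisted Levi subgroups.

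In this paper we give a complete classification for $G=G_2$ and $p=2$, the torsion prime of this group. There is no restriction on the depth, the characteristic of $k$, or the size $q$ of the residue field. The earlier explicit treatments of $G_2$ in \cite{BB} and \cite{AX} assume $p\neq 2,3$. The local Langlands correspondence of Gan--Savin (\cite{GS}) allows $p=2$ when $k$ has characteristic zero, but does not provide inducing data.

We now describe the three kinds of input. Let $\fg=\Lie(G)$. An invariant form and an additive character attach to $X\in\fg_{x,-r}$ a character $\psi_X$ of the Moy--Prasad group $G_{x,(r/2)+}$.

First let $T$ be an elliptic maximal torus that splits over a tame extension. Call an irreducible representation of $N_G(T)(k)$ \textit{generic} of depth $r>0$ if it contains the character $\psi_X$ of $T(k)_r$, for some $X\in\Lie(T)$ on which every root has valuation $-r$.

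Next, each of the two quaternion algebras $Q$ over $k$ gives a form $H_Q\subset G$ of $\SO_4$, with
\begin{equation*}
H_Q(k)=\{(g,g')\in Q^\times\times Q^\times \mid \Nrd g=\Nrd g'\}/k^\times .
\end{equation*}
Its irreducible representations are obtained by restriction from those of $Q^\times\times Q^\times$, which are known for all $p$ (\cite{BH}). Call such a representation of depth $r>0$ \textit{singular} if its restriction to at least one of the two factors $\SL_1(Q)$ has depth less than $r$.

Finally, suppose $r$ has even denominator and $X\in\fg_{x,-r}/\fg_{x,-r/2}$ has stable image in $\fg_{x,-r}/\fg_{x,-r+}$. Let $R_X$ be the stabilizer of $X$ in $G_{x,0}$. We use a Borel subgroup over $\bar k$ to define a normal subgroup $P_X\subset R_X$, and we show that $\psi_X$ extends to a character of $P_X$ and that $R_X/P_X$ is an elementary abelian $2$-group. Given an extension $\theta$, let $R_\theta$ be its stabilizer in $R_X$, and let $Z_\theta/\ker\theta$ be the center of $R_\theta/\ker\theta$. A \textit{stable input} is a tuple $(x,X,\theta,\zeta)$, where $\zeta$ is a character of $Z_\theta$ extending $\theta$.

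\begin{Thm}[proved in Section \ref{sec-class}]\label{thm-main}
Let $G=G_2$ and $p=2$. The irreducible supercuspidal representations of $G(k)$ of depth $r>0$ form three disjoint families, which are in bijection with the following sets of objects of depth $r$.
\begin{enumerate}
\item[1.] The $G(k)$-conjugacy classes of pairs $(T,\sigma)$, where $T$ is a tame elliptic maximal torus and $\sigma$ is a generic representation of $N_G(T)(k)$.
\item[2.] The pairs $(Q,\sigma)$, where $Q$ is one of the two quaternion algebras and $\sigma$ is a singular supercuspidal representation of $H_Q(k)$.
\item[3.] The $G(k)$-conjugacy classes of stable inputs. These exist only if $r$ has denominator $2$ or $6$.
\end{enumerate}
Each representation is compactly induced from a compact open subgroup described below. The first bijection multiplies formal degrees by $q^{6r}$, and the second multiplies them by $q^{4r}$.
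\end{Thm}

The second bijection extends to all singular representations, supercuspidal or not (Theorem \ref{thm-hecke}). The group $\SO_4$ is not a twisted Levi subgroup of $G_2$. It appears because its center $\mu_2$ has nonzero Lie algebra in characteristic two.

Section \ref{sec-reduction} follows the strategy of Howe--Moy (\cite{HM}). The groups $J_y$ and the approximation argument there are adapted from \cite{Adler} and \cite{Yu}, and factoring intertwining operators across walls is an idea also used in \cite{AFMO}. Minimal $K$-types for $G_2$ were first studied in \cite{Moy}. For $q>2$, the construction of the first family is a case of \cite{FS}. The third family is modeled on Carayol's representations of $\GL_n$ (\cite{Carayol}). The difficulty there is that regular centralizers in characteristic two need not be commutative, and we replace them by the group scheme studied by Yun--Zhu (\cite{YZ}). The recent preprint \cite{Pre} concerns inducing pairs for supercuspidal representations in a general setting. We do not use it, and we have not compared its inducing data with ours.

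We do not treat $p=3$, and we do not compute Langlands parameters. In the third family we express the formal degree in terms of $R_\theta$ and $Z_\theta$, but we do not evaluate it in closed form.

\subsection{Structure of the paper}

In Section \ref{sec-types} we list the minimal $K$-types that must be considered. In Section \ref{sec-reduction} we treat those coming from a torus or from $\SO_4$, and in Section \ref{sec-stable} we treat the remaining stable vectors. In Section \ref{sec-class} we prove Theorem \ref{thm-main} and return to epipelagic representations.

\subsection{Notation}

From now on $p=2$ and $G$ is the split group of type $G_2$. Let $v$ be the normalized valuation of $k$, extended to $\bar k$. Let $\resk$ be the residue field, $\varpi$ a uniformizer, and $K$ the maximal unramified extension. We also regard $G$ as a Chevalley group over $\bZ_{(2)}$, with opposite Borel subgroups $B=T_0U$ and $B^-=T_0U^-$, and we write $\ft=\Lie(T_0)$. The simple roots are $\alpha$ (short) and $\beta$ (long). For a root $\delta$ we have the root homomorphism $u_\delta$, the root vector $E_\delta$, and $Z_\delta=d\check\delta(1)$. Roots are viewed as functions on an apartment by choosing a hyperspecial origin.

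The invariant form $\la\,,\ra$ on $\fg$ for which short coroots have square length $2$ is perfect over $\bZ[1/3]$. Fix a character $\psi$ of $k$ that is trivial on the maximal ideal but not on the ring of integers. The dual of a lattice $L$ under $\psi\la\,,\ra$ is written $L^*$.

We write $\cB(G)$ for the building over $k$, $G_{x,t}\subset G(k)$ and $\fg_{x,t}\subset\fg(k)$ for the Moy--Prasad filtrations, and $\sG_x$ for the reductive quotient. The stabilizer of $x$ is $G_x=G_{x,0}$, and $\fg_{x,t}^*=\fg_{x,(-t)+}$. For $0<t\le t'\le 2t$ we use the Moy--Prasad isomorphism $G_{x,t}/G_{x,t'}\simeq\fg_{x,t}/\fg_{x,t'}$.

Throughout, $r>0$ and
\begin{equation*}
s=r/2,\qquad \sV_x=\fg_{x,-r}/\fg_{x,-r+}.
\end{equation*}
The image of $X\in\fg_{x,-r}$ in $\sV_x$ is $\bar X$, and $\psi_X$ is the character $\psi\la X,\cdot\ra$ of $G_{x,s+}/G_{x,r+}\simeq\fg_{x,s+}/\fg_{x,r+}$. A representation \textit{contains} $(x,\bar X)$ if it contains the restriction of $\psi_X$ to $G_{x,r}$. We call $\bar X$ \textit{stable} if over $\bar\resk$ its $\sG_x$-orbit is closed and its stabilizer is finite. If $x$ and $r$ are rational, then $x$ is hyperspecial over a finite extension, and multiplication by an element of valuation $r$ embeds $\sV_x$ in $\fg(\bar\resk)$.

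Nondegenerate subspaces of $\fg$ carry their self-dual measures. Formal degrees $\Deg$ are taken with $\vol(G_{x,t})=\vol(\fg_{x,t})$ for $t>0$, and similarly for the subgroups of $G$ that occur below.

\section{Minimal $K$-types}\label{sec-types}

\subsection{Review of intertwining}

We use the following standard facts. An irreducible representation of depth $r$ contains some $(x,\bar X)$, and every such $\bar X$ is nonzero. Conversely, if it contains $(x,\bar X)$ and $0$ is not in the orbit closure of $\bar X$, then it has depth $r$ (\cite{MP}). Any two characters of compact open subgroups that occur in one irreducible representation intertwine. If an irreducible representation of a compact open subgroup is intertwined only by that subgroup, its compact induction is irreducible and supercuspidal (\cite[11.4]{BH}).

\begin{Lem}\label{lem-cosets}
For $i=1,2$, let $y_i\in\cB(G)$ and $X_i\in\fg_{y_i,-r}$. Let $L_i$ be a lattice between $\fg_{y_i,r}$ and $\fg_{y_i,s+}$, and let $\Gamma_i\subset G_{y_i,s+}$ be the corresponding group. If $\psi_{X_1}=\psi_{X_2}$ on $\Gamma_1\cap\Gamma_2$, then $X_1+L_1^*$ meets $X_2+L_2^*$. The same holds with $G$ replaced by its split subgroup $\SO_4$.
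\end{Lem}

\textit{Proof}. Choose an apartment containing $y_1$ and $y_2$. At both points the Moy--Prasad isomorphism is given by $u_\delta(c)\mapsto cE_\delta$ and $\lambda(1+c)\mapsto c\,d\lambda(1)$, for roots $\delta$ and cocharacters $\lambda$. So every element of $L_1\cap L_2$ is the image, at both points, of a single element of $\Gamma_1\cap\Gamma_2$. Thus $X_1-X_2\in(L_1\cap L_2)^*=L_1^*+L_2^*$. \qed

\begin{Lem}\label{lem-stable-int}
Suppose $\bar X\in\sV_x$ is stable, $\bar Y\in\sV_y$, and $\psi_X=\psi_Y$ on $G_{x,r}\cap G_{y,r}$. Then $y=x$ and $\bar Y=\bar X$.
\end{Lem}

\textit{Proof}. This is the argument of \cite[Lemma 2.3]{RY}. By Lemma \ref{lem-cosets}, some lift of $\bar X$ lies in $Y+\fg_{y,-r+}$. In an apartment containing $x$ and $y$, all weights of $\bar X$ are therefore nonnegative on $y-x$. If $y\ne x$, they are all nonnegative on some nonzero cocharacter, which contradicts stability. \qed

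\subsection{Stable vectors}

Call an element of $\fg$ over a field \textit{full} if it lies in $\fb^-+aE_\alpha+bE_\beta$ with $ab\neq0$. The set of full elements is preserved by $B^-$.

\begin{Lem}\label{lem-opposite}
If $Y$ is full and $Y\in\Ad(g)\fb$, then $g\in U^-B$.
\end{Lem}

\textit{Proof}. Write $g\in nwB$ with $n\in U^-$ and $w$ in the Weyl group. Then $\Ad(n^{-1})Y$ is full and lies in $\Ad(w)\fb$. So $w^{-1}\alpha$ and $w^{-1}\beta$ are positive, and $w=1$. \qed

In the epipelagic case, the points $x$ in the next result are known from \cite{RY} and \cite{FR}. We also need a normal form for the vector.

\begin{Prop}\label{prop-stable}
Suppose $X\in\fg_{x,-r}$ and $\bar X$ is stable.
\begin{enumerate}
\item[1.] After conjugation by $G(K)$, the point $x$ lies in the apartment of $T_0$, we have $\delta(x)\equiv-r\Ht(\delta)\bmod\bZ$ for all roots $\delta$, and $\bar X$ is full.
\item[2.] The number $r$ is rational, with denominator $m\in\{2,3,6\}$.
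\item[3.] If $m=3$, then $X\in\Lie(T)$ for a tame maximal $k$-torus $T$ with $x\in\cB(T)$, and $v(d\delta(X))=-r$ for all roots $\delta$ of $T$.
\end{enumerate}
\end{Prop}

\textit{Proof}. Regular semisimple elements are dense, so for the first part we may assume that $T=Z_G(X)^\circ$ is a maximal torus. Let $\mathcal P$ be the set of Borel subgroups $gB^-g^{-1}$ over $k^{\rm sep}$ such that $\Ad(g^{-1})X$ is full. We claim that $T(k^{\rm sep})$ acts simply transitively on $\mathcal P$. To check this we may take $T=T_0$. By Lemma \ref{lem-opposite}, each member of $\mathcal P$ is represented by a unique $g\in U$. Since $U$ acts simply transitively on $X+\fu$, this identifies $\mathcal P$ with $\{X+aE_\alpha+bE_\beta\mid ab\ne0\}$. The claim follows because $G$ is adjoint.

The field $K$ has dimension at most one, so $H^1(K,T)=1$ and some member of $\mathcal P$ is defined over $K$. It contains a split maximal torus whose apartment contains $x$. After conjugation, then, $X$ is full and $x$ lies in the apartment of $T_0$. If the coefficient of a simple root vanished in $\bar X$, the negative of the corresponding fundamental coweight would be nonnegative on all weights of $\bar X$. This contradicts stability, and the first part follows.

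Let $m$ be the order of $r$ in $\mathbb R/\bZ$. The roots in $\sV_x$ and $\sG_x$ are those of height congruent to $1$ and $0$ modulo $m$, respectively. The positive roots have heights $1,1,2,3,4,5$, which gives
\begin{equation*}
\begin{array}{c|ccccccc}
m&1&2&3&4&5&6&>6\\ \hline
\dim\sV_x&14&8&5&4&3&3&2\\
\dim\sG_x&14&6&4&4&4&2&2
\end{array}
\end{equation*}
A stable vector can exist only if $\dim\sV_x>\dim\sG_x$. This proves the second part.

Let $m=3$. Then $\sG_x$ has roots $\pm(2\alpha+\beta)$, and $\sV_x$ is the sum of the line of weight $\beta$ and a space of binary cubics with weights $3\alpha+\beta$, $\alpha$, $-\alpha-\beta$, $-3\alpha-2\beta$. If the cubic component of $\bar X$ had a repeated root, a conjugate of $\bar X$ would involve only positive roots. So $\bar X$ is conjugate to $aE_\beta+bE_{3\alpha+\beta}+cE_{-3\alpha-2\beta}$ with $abc\ne0$. This element of the long-root $\mathfrak{sl}_3$ has three distinct nonzero eigenvalues $y_i$. The roots of $G$ take the values $\pm y_i$ and $y_i-y_j$ on it, so it is regular semisimple in $\fg(\bar\resk)$. The point $x$ is hyperspecial over $K(\varpi^{1/3})$, and $Z_G(X)^\circ$ therefore extends to a maximal torus of the corresponding reductive model. This proves the third part. \qed

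\subsection{Vectors attached to subgroups}

Let $\gamma$ and $\gamma'$ be orthogonal roots. The subgroup with roots $\pm\gamma,\pm\gamma'$ is isomorphic to $\SO_4$. It is self-normalizing, and it is the centralizer of its center $\check\gamma(\mu_2)=\check\gamma'(\mu_2)$. The other eight roots have the form $\frac12(i\gamma+j\gamma')$ with $i,j$ odd. A $k$-subgroup has \textit{type} $\SO_4$ if it is geometrically conjugate to this one. Since $H^1(k,G)=1$ and $H^1(k,\SO_4)=H^2(k,\mu_2)$, these subgroups form two $G(k)$-conjugacy classes, represented by the groups $H_Q$. They split over $K$.

In characteristic two we have $\ft=\{(y_1,y_2,y_3)\mid\sum y_i=0\}$. The short roots take the values $y_i$, and the long roots orthogonal to them take the same values $y_j-y_l=y_i$. So if $Y\in\ft(\bar\resk)$ is nonzero, there are two possibilities. Either no root vanishes on $Y$, and then the stabilizer of $Y$ in the Weyl group is $\{\pm1\}$; or the vanishing roots are $\pm\gamma,\pm\gamma'$, and $Y$ is a multiple of $Z_\gamma=Z_{\gamma'}$. The latter element is the canonical generator of the Lie algebra of the center of $\SO_4$.

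A \textit{datum} $\fd$ of depth $r$ consists of a $k$-subgroup $H\subset G$ with Lie algebra $\fh$, a set $\cY\subset\cB(H)\subset\cB(G)$, and a vector $\bar X_y\in\fh_{y,-r}/\fh_{y,-r+}$ for each $y\in\cY$, of one of the following types.
\begin{itemize}
\item[(T)] $H$ is a tame maximal torus, $\cY=\cB(H)$, and the $\bar X_y$ are represented by one element $X\in\fh$ with $v(d\delta(X))=-r$ for all roots $\delta$.
\item[(C)] $H$ has type $\SO_4$, $r\in\bZ$, $\cY=\cB(H)$, and $\bar X_y$ is $c$ times the canonical central element, for a fixed $c\in k$ with $v(c)=-r$.
\item[(W)] $H$ has type $\SO_4$, with simple factors $D,D'$ (in either order) having roots $\pm\gamma,\pm\gamma'$, and $r\in\frac12+\bZ$. We have $\cY=\{z\}\times\cB(D')$ for a point $z\in\cB(D)$ with $\gamma(z)\in\frac12+\bZ$. The $\bar X_y$ are represented by one element $X\in\Lie(D)_{z,-r}$ whose image is $aE_\gamma+bE_{-\gamma}$ with $ab\ne0$.
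\end{itemize}
In (W) the roots are taken over $K$. We write $\Irr(G,\fd)$ for the set of irreducible representations of $G(k)$ that contain $(y,\bar X_y)$ for some $y\in\cY$. They have depth $r$.

\begin{Prop}\label{prop-exhaust}
An irreducible representation $\pi$ of $G(k)$ of depth $r$ satisfies exactly one of the following.
\begin{enumerate}
\item[1.] It lies in $\Irr(G,\fd)$ for some datum $\fd$.
\item[2.] It contains a stable vector, and $r$ has denominator $2$ or $6$.
\end{enumerate}
\end{Prop}

\textit{Proof}. Among the pairs $(x,\bar X)$ contained in $\pi$, choose one with $\dim\sV_x$ minimal. We claim that the orbit of $\bar X$ is closed. If not, by \cite[Corollary 4.3]{Kempf} there is a cocharacter $\lambda$ of $\sG_x$, defined over $\resk$, such that $\lim_{t\to0}\lambda(t)\bar X$ exists and lies outside the orbit. Lift $\lambda$ to a split maximal torus whose apartment contains $x$, and lift $\bar X$ to a sum $X$ of weight vectors of nonnegative $\lambda$-weight. For $y=x+\epsilon\lambda$ with $\epsilon>0$ small, we have $G_{y,r}\subset G_{x,r}$ and $X\in\fg_{y,-r}$. So $\pi$ contains a vector of $\sV_y\simeq\sV_x^\lambda$, which contradicts minimality.

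Suppose $r\in\bZ$. Then $\sV_x\simeq\Lie(\sG_x)$ and $\bar X$ is semisimple, so it lies in the Lie algebra of a maximal $\resk$-torus of $\sG_x$. Lift this to an unramified maximal $k$-torus whose building contains $x$. The two possibilities described above give data of types (T) and (C).

Suppose $r\notin\bZ$. If $\bar X$ is stable, Proposition \ref{prop-stable} gives either case 2 or a datum of type (T). Otherwise the reduced stabilizer of $\bar X$ is infinite. It is reductive because the orbit is affine (\cite{Richardson}), so it contains a nontrivial $\resk$-torus. Extend this to a maximal $\resk$-torus and lift as before. The weights of $\bar X$ are roots that vanish on a nontrivial subtorus, so they lie in one pair $\{\pm\gamma\}$. Both occur, since the orbit is closed. Hence $\gamma(x)\equiv-r\equiv-\gamma(x)\bmod\bZ$, and the pair is Galois stable. This gives a datum of type (W).

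Finally, a datum whose depth has even denominator has type (W), and then $\bar X_y$ is fixed by a torus of $D'$. So Lemma \ref{lem-stable-int} shows that the two cases exclude each other. \qed

\section{Reduction to a torus or to $\SO_4$}\label{sec-reduction}

Fix a datum $\fd$. Let $N=N_G(H)(k)$, which equals $H(k)$ in types (C) and (W), and let $S\subset N$ be the stabilizer of $\fd$. Let $\fm$ be the sum of the root spaces outside $\fh$. The orthogonal decomposition $\fg=\fh\oplus\fm$ is compatible with the filtration at each $y\in\cY$. We write $X\in\fh_{y,-r}$ for a lift of $\bar X_y$.

\subsection{The groups $J_y$}

\begin{Lem}\label{lem-ad}
Let $Y\in X+\fh_{y,-r+}$. Then $\ad Y$ maps $\fm_{y,t}$ onto $\fm_{y,t-r}$ for all $t$. Its eigenvalues have valuation $-r$ on $\fm$ and valuation greater than $-r$ on $\fh$.
\end{Lem}

\textit{Proof}. It suffices to show that on the associated graded spaces, $\ad\bar X_y$ is invertible on $\fm$ and nilpotent on $\fh$. This is clear in type (T). In characteristic two, $\ad Z_\gamma$ is $0$ on $\fh$ and $1$ on $\fm$, which settles type (C). Also $(\ad E_{\pm\gamma})^2=0$, since this operator is twice a divided power. Hence $\ad(aE_\gamma+bE_{-\gamma})^2=ab\ad Z_\gamma$, which settles type (W). \qed

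Let $J_y\supset J_y^+$ be the preimages in $G_{y,s}$ of the images of $\fm_{y,s}$ and $\fm_{y,s+}$ in $\fg_{y,s}/\fg_{y,r}$. Let $\chi_y$ be the restriction of $\psi_X$ to $J_y^+$. It factors through $\fh_{y,r}/\fh_{y,r+}$, so it depends only on $\bar X_y$ and takes values in $\{\pm1\}$. The group $J_y$ normalizes $\chi_y$, and the commutator induces the pairing $\psi\la X,[\,\cdot,\cdot\,]\ra$ on $J_y/J_y^+\simeq\fm_{y,s}/\fm_{y,s+}$. This pairing is nondegenerate by Lemma \ref{lem-ad}. So $J_y$ has a unique irreducible representation $\eta_y$ containing $\chi_y$, and $\dim\eta_y=[J_y:J_y^+]^{1/2}$.

Since $\fm_{y,s+}^*=\fm_{y,-s}=[X,\fm_{y,s}]$, we have $\vol(\fm_{y,s})\vol(\fm_{y,s+})=q^{-r\dim\fm}$. Therefore
\begin{equation}\label{eqn-vol}
\frac{\dim\eta_y}{\vol(J_y)}=\frac{q^{r\dim\fm/2}}{\vol(H_{y,r})}.
\end{equation}

Let $e_y$ and $f_y$ be the idempotent measures attached to $(J_y^+,\chi_y)$ and $(H_{y,r},\chi_y)$. Products of measures are convolutions. Let $\Irr(N,\fd)$ be the set of irreducible representations $\sigma$ of $N$ with $f_y\sigma\ne0$ for some $y\in\cY$.

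\begin{Lem}\label{lem-hensel}
\begin{enumerate}
\item[1.] Every element of $X+\fg_{y,-r+}$ is $G_{y,0+}$-conjugate to an element of $X+\fh_{y,-r+}$. For elements of $X+\fh_{y,-r+}+\fm_{y,-s}$, the conjugating element can be chosen in $J_y$.
\item[2.] A smooth representation $\pi$ contains $(y,\bar X_y)$ if and only if $e_y\pi\ne0$.
\end{enumerate}
\end{Lem}

\textit{Proof}. Let $Y\in X+\fh_{y,-r+}+\fm_{y,t-r}$ with $t>0$. By Lemma \ref{lem-ad} there is $W\in\fm_{y,t}$ such that $Y+[W,X]\in\fh$. Let $g\in G_{y,t}$ correspond to $W$ modulo $G_{y,2t}$. Then $\Ad(g)Y\in X+\fh_{y,-r+}+\fm_{y,(t-r)+}$, and $g\in J_y$ if $t\ge s$. Repeating this and passing to the limit proves the first part.

If $\pi$ contains $(y,\bar X_y)$, it contains a character $\psi_Y$ of $G_{y,s+}$ with $Y\in X+\fg_{y,-r+}$. By the first part we may take $Y\in\fh$, and then $\psi_Y$ restricts to $\chi_y$. The converse holds because $G_{y,r}\subset J_y^+$. \qed

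\begin{Prop}\label{prop-int}
\begin{enumerate}
\item[1.] Let $y,z\in\cY$. If $g\in G(k)$ and $e_yge_z\ne0$, then $g\in J_ySJ_z$. If $h\in N$ and $f_yhf_z\ne0$, then $h\in S$.
\item[2.] If $\Irr(G,\fd)$ meets $\Irr(G,\fd')$, then $\fd$ and $\fd'$ are conjugate under $G(k)$. If two data have the same group $H$ and $\Irr(N,\fd)$ meets $\Irr(N,\fd')$, then they are conjugate under $N$.
\end{enumerate}
\end{Prop}

\textit{Proof}. Let $\fd_1,\fd_2$ be data of depth $r$, with points $y_i\in\cY_i$ and lifts $X_i$. We first show that $\fd_1=\fd_2$ if some $Y$ lies in both cosets $X_i+(\fh_i)_{y_i,-r+}$.

By Lemma \ref{lem-ad}, the element $Y$ determines the decomposition $\fg=\fh_i\oplus\fm_i$. This determines $H_i$. Indeed, in type (T) we have $H_i=Z_G(Y)^\circ$, and otherwise $H_i$ is the centralizer of the subgroup $\mu_2$ that defines the decomposition. In type (T) there is nothing more to prove. In type (C), the eigenvalues of $\ad Y$ on $\fm$ determine the leading term of $c$. In type (W), choose an apartment of $H$ over $K$ containing $y_1$ and $y_2$, and let $\gamma$ be as in the definition of $\fd_1$. The coefficients of $E_\gamma$ and $E_{-\gamma}$ in $Y$ have valuations with sum $-2r$. Since $Y\in\fh_{y_2,-r}$, this forces $\gamma(y_1)=\gamma(y_2)$, and both coefficients survive in $\bar X_{y_2}$. Thus $\fd_1=\fd_2$.

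Now suppose that $\chi_{y_1}$ and $\chi_{y_2}$ agree on $J_{y_1}^+\cap J_{y_2}^+$. The dual of $\fh_{y,r}\oplus\fm_{y,s+}$ is $\fh_{y,-r+}\oplus\fm_{y,-s}$. So Lemmas \ref{lem-cosets} and \ref{lem-hensel} and the previous paragraph give $j_i\in J_{y_i}$ with $j_1\fd_1=j_2\fd_2$. The statements about $G(k)$ follow by taking $\fd_1=\fd$ and $\fd_2=g\fd$ or $g\fd'$.

If $H$ is split of type $\SO_4$, the statements about $N$ follow in the same way from Lemma \ref{lem-cosets} for $H$. In all other cases $H_{y,r}$ is normal in $N$ and independent of $y$, and the restriction of $\chi_y$ to it determines $\fd$. \qed

\subsection{Tori and anisotropic $\SO_4$}

\begin{Prop}\label{prop-compact}
Suppose $H$ is anisotropic, so that $\cY=\{x\}$. There is a representation $\omega$ of $S/H_{x,0+}$ that extends $\eta_x$ to $S\ltimes J_x$. For an irreducible representation $\Lambda$ of $S$ containing $(H_{x,r},\chi_x)$, define
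\begin{equation*}
\tilde\Lambda(hj)=\Lambda(h)\otimes\omega(h)\eta_x(j)\qquad(h\in S,\ j\in J_x).
\end{equation*}
Then $\ind_S^N\Lambda\mapsto\ind_{SJ_x}^{G(k)}\tilde\Lambda$ is a bijection $\Irr(N,\fd)\to\Irr(G,\fd)$. Its image consists of supercuspidal representations, and it multiplies formal degrees by $q^{r\dim\fm/2}$.
\end{Prop}

\textit{Proof}. Over a tame splitting field, Chevalley's commutator formula shows that $[H_{x,0+},J_x]$ lies in the group generated by $H_{x,r+}$ and the root subgroups of $\fm$ of level $s+$. So $S$ acts on $J_x/\ker\chi_x$ through the finite group $\bar S=S/H_{x,0+}$.

A Sylow $2$-subgroup of $\bar S$ has order at most two. For a torus, $H(k)/H_{x,0+}$ has odd order and $S/H(k)\subset\{\pm1\}$. For $H_Q$ with $Q$ a division algebra, $H_{x,0}$ has index two in $H(k)$ and its reductive quotient is a torus. The obstruction to the existence of $\omega$ lies in $H^2(\bar S,\bC^\times)$. It is killed by $\dim\eta_x$, which is a power of two, and it vanishes on a cyclic Sylow $2$-subgroup. Hence it is zero.

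Since $S\cap J_x=H_{x,r}$, the map $\Lambda\mapsto\tilde\Lambda$ is a bijection onto the irreducible representations of $SJ_x$ containing $\chi_x$, with inverse $\Hom_{J_x}(\eta_x,-)$. By Proposition \ref{prop-int}, the induced representations on each side are irreducible and pairwise inequivalent. They exhaust the two sets by Lemma \ref{lem-hensel} and Frobenius reciprocity. The last statement follows from (\ref{eqn-vol}). \qed

\begin{Lem}\label{lem-isotropic}
If $H$ is an isotropic torus, no member of $\Irr(G,\fd)$ is supercuspidal.
\end{Lem}

\textit{Proof}. Suppose $\pi$ contains $(y,\bar X_y)$. Let $\lambda$ be a nonzero $k$-cocharacter of $H$, and let $U_\lambda$ be the unipotent radical of the associated parabolic subgroup. Write $e_t$, $J_t$, $J_t^+$ for the objects attached to $y+t\lambda$. Each $J_t^+$ has an Iwahori factorization with respect to $\lambda$, and its character is trivial on the two unipotent factors. As $t$ increases, the middle factor is constant, the factor in $U_{-\lambda}$ decreases, and the factor in $U_\lambda$ increases to $U_\lambda(k)$. Hence $e_{t''}e_{t'}e_t=e_{t''}e_t$ for $t<t'<t''$.

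The groups change only at a discrete set of values. If $t$ and $t'$ lie just on either side of such a value $o$, then $J_t^+/J_o^+$ and $J_{t'}^+/J_o^+$ are in perfect duality under the commutator pairing. So $e_te_{t'}e_t=[J_t^+:J_o^+]^{-1}e_t$. It follows that $e_{t'}$ is injective on $e_t\pi$ for all $t<t'$ outside the discrete set. For small $t$ we have $G_{y+t\lambda,r}\subset G_{y,r}$, so $e_t\pi\ne0$ by Lemma \ref{lem-hensel}. Letting $t'\to\infty$ shows that the Jacquet module of $\pi$ for $U_\lambda$ is nonzero. \qed

\subsection{An isomorphism of Hecke algebras}

In this subsection $H$ is split of type $\SO_4$. Thus $\cY$ is a product of two trees in type (C), and a tree in type (W). An apartment of $\cY$ is its intersection with an apartment of $H$, when this is nonempty. On such an apartment one element $X$ represents all the $\bar X_y$. Each of $H_{y,r}$, $J_y^+$, $J_y$ is the product, in any order, of the level-$r$ subgroup of the torus and its root subgroups (\cite[6.4.48]{BT}). The measures $f_y$ and $e_y$ factor accordingly, and $\chi_y$ is trivial on the root subgroups of $\fm$.

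In an apartment of $\cY$, an \textit{$H$-wall} is a level set on which a root of $H$ is nonconstant on the apartment and takes a value in $\bZ$ or $r+\bZ$. An \textit{$\fm$-wall} is a level set on which a root of $\fm$ takes a value in $s+\bZ$. A \textit{chamber} is a component of the complement of all walls in $\cY$. The objects $H_{y,r}$, $f_y$, $J_y=J_y^+$ and $e_y$ are constant on a chamber, so we index them by chambers. Two chambers are \textit{adjacent} at $o$ if they are distinct, their closures contain $o$, and the walls of an apartment that pass through $o$ coincide.

If such a point $o$ lies on an $\fm$-wall, then $H_{y,r}$ is constant near $o$. In type (C) this holds because no $\fm$-wall is parallel to an $H$-wall. In type (W), the group $H_{y,r}$ changes only where $\gamma'(y)\in\frac12+\bZ$. There every root of $\fm$ takes a value in $\frac12\bZ$, whereas $s\notin\frac12\bZ$.

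\begin{Lem}\label{lem-wall}
Suppose $o$ is a point of adjacency on an $\fm$-wall, and let $n=\dim\eta_o$. There is a number $c_o=\pm n^{1/2}$, depending only on the $S$-orbit of $o$, such that
\begin{equation*}
e_ze_ye_z=c_o^{-2}e_z,\qquad e_we_ye_z=c_o^{-1}e_we_z
\end{equation*}
for distinct chambers $y,z$ (respectively $w,y,z$) at $o$. In type (C) we can take $c_o=q^{1/2}$.
\end{Lem}

\textit{Proof}. Any two chambers $y\ne z$ at $o$ lie on opposite sides of $o$ in some apartment. No root of $\fm$ is constant on this apartment. So $J_y/J_o^+$ and $J_z/J_o^+$ are complementary isotropic subgroups of $J_o/J_o^+$. The algebra of measures on $J_o$ cut out by $e_o$ is $\End(\eta_o)$. In it, $e_y$ and $e_z$ are orthogonal projections onto lines, with $\tr(e_ye_z)=1/n$. This gives the first formula. If there are only two chambers at $o$, we take $c_o=n^{1/2}$. This always happens in type (C), where $n=q$.

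Otherwise $o$ is a vertex of the tree of $D'$. For three distinct chambers we have $e_we_ye_z=\kappa e_we_z$ with $|\kappa|=n^{-1/2}$. The number $\kappa$ is real, because the measures are real. The group $D'_o\subset S$ acts on the chambers at $o$ through $\SL_2(\resk)=\PGL_2(\resk)$, which is triply transitive. So $\kappa$ is independent of the triple, and we take $c_o=\kappa^{-1}$. \qed

For chambers $y,z$, let $c(y,z)$ be the product of the numbers $c_o$ over the $\fm$-walls that separate them in an apartment. This does not depend on the apartment, and it is $S$-invariant. Write $\cH(N)$ and $\cH(G)$ for the algebras of locally constant, compactly supported measures on $N$ and $G(k)$.

\begin{Thm}\label{thm-hecke}
For all chambers $y,z$ there is a linear bijection
\begin{equation*}
\Phi:f_y\cH(N)f_z\to e_y\cH(G)e_z,\qquad \Phi(f_yhf_z)=c(y,hz)\,e_yhe_z\quad(h\in S),
\end{equation*}
and these maps respect convolution. They induce a bijection $\Irr(N,\fd)\to\Irr(G,\fd)$. It matches the supercuspidal representations on the two sides and multiplies their formal degrees by $q^{4r}$.
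\end{Thm}

\textit{Proof}. By Proposition \ref{prop-int}, an element $\phi\in f_y\cH(N)f_z$ is supported on $S$. Define $\Phi(\phi)=e_y(c\phi)e_z$, where $c$ denotes the function $h\mapsto c(y,hz)$. This gives the stated formula, and the same proposition shows that $\Phi$ is surjective.

Next we prove $\Phi(\phi\phi')=\Phi(\phi)\Phi(\phi')$. The set of $\phi'$ for which this holds for all $\phi$ is closed under sums and products, and it contains $hf_z$ for $h\in S$. If $y=y_0,\dots,y_l=z$ is a minimal gallery in an apartment, then $f_yf_z=f_{y_0}\cdots f_{y_l}$, because each root subgroup varies monotonically along the gallery. So we may assume $\phi'=f_yf_z$ with $y,z$ adjacent at a point $o$. By $S$-equivariance we may assume $\phi=f_xf_y$ for a chamber $x$. The group $H_{y,r}\subset H_{o,0+}$ fixes $z$. So the identity to be proved is
\begin{equation}\label{eqn-mult}
c(x,y)c(y,z)\,e_xe_ye_z=c(x,z)\,e_xf_ye_z .
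\end{equation}

Suppose $o$ is not on an $\fm$-wall. Then $c(y,z)=1$ and $c(x,y)=c(x,z)$. In an apartment containing $y$ and $z$, the groups $J_y$ and $J_z$ have the same root subgroups for $\fm$. Hence $e_ye_z=f_ye_z$, which gives (\ref{eqn-mult}).

Suppose $o$ is on an $\fm$-wall. Then $f_ye_z=e_z$ and $c(y,z)=c_o$. Let $w$ be the chamber at $o$ on the side of $x$. We have $c(x,w')=c_o\,c(x,w)$ for every other chamber $w'$ at $o$. In an apartment containing $x$ and $o$, each factor of $J_w$ lies in $J_x$ or in $J_o^+$. Hence $e_xe_o=e_xe_we_o=e_xe_w$. Since $e_y=e_oe_y$ and $e_z=e_oe_z$, it suffices to prove
\begin{equation*}
c(x,y)\,c_o\,e_we_ye_z=c(x,z)\,e_we_z .
\end{equation*}
This is immediate if $w=y$. If $w=z$ it is the first formula of Lemma \ref{lem-wall}, and otherwise it is the second.

For $\phi\in f_y\cH(N)f_y$, define $\tr\phi$ by requiring that the restriction of $\phi$ to $H_{y,r}$ be $(\tr\phi)f_y$. Define $\tr$ on $e_y\cH(G)e_y$ in the same way. Since $S\cap J_y=H_{y,r}$, the map $\Phi$ preserves $\tr$. If $\Phi(\phi)=0$, then $\tr(\phi\phi^*)=\tr(\Phi(\phi)\Phi(\phi^*))=0$, so $\phi=0$. Thus $\Phi$ is bijective.

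Choose representatives $y_i$ for the finitely many $S$-orbits of chambers, and put
\begin{equation*}
\Pi_N=\bigoplus_i\cH(N)f_{y_i},\qquad\Pi_G=\bigoplus_i\cH(G)e_{y_i}.
\end{equation*}
These representations are finitely generated and projective, and $\Phi$ identifies their endomorphism algebras. Their irreducible quotients are $\Irr(N,\fd)$ and $\Irr(G,\fd)$. Indeed, moving from a point of $\cY$ into a neighboring chamber shrinks $H_{y,r}$ and $G_{y,r}$, and then Lemma \ref{lem-hensel} applies. For $\Pi=\Pi_N$ or $\Pi_G$, the functor $\Hom(\Pi,-)$ gives a bijection from these quotients to the simple $\End(\Pi)$-modules. This gives the required bijection.

We claim that an irreducible quotient of $\Pi$ is supercuspidal if and only if its module is projective. A supercuspidal quotient is a direct summand of $\Pi$, so its module is projective. Conversely, a simple projective module has the form $\Hom(\Pi,\epsilon\Pi)$ for an idempotent $\epsilon\in\End(\Pi)$. A nonzero subrepresentation $W\subset\epsilon\Pi$ satisfies $\Hom(\Pi,W)\ne0$, since otherwise $W$ would be orthogonal to the generators of the unitary representation $\Pi$. By simplicity $\epsilon\in\Hom(\Pi,W)$, so $W=\epsilon\Pi$. Thus $\epsilon\Pi$ is irreducible, and its matrix coefficients have compact support. This proves the claim.

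Finally, write a supercuspidal $\sigma\in\Irr(N,\fd)$ as $\cH(N)\epsilon$, with $\epsilon\in f_y\cH(N)f_y$ idempotent. Its image is $\pi=\cH(G)\Phi(\epsilon)$. Schur orthogonality gives
\begin{equation*}
\Deg(\sigma)\vol(H_{y,r})=\tr\epsilon=\tr\Phi(\epsilon)=\Deg(\pi)\vol(J_y),
\end{equation*}
and we conclude by (\ref{eqn-vol}). \qed

\subsection{Singular representations and inducing subgroups}

\begin{Lem}\label{lem-singular}
Let $H$ have type $\SO_4$. An irreducible representation $\sigma$ of $H(k)$ of depth $r$ is singular if and only if it lies in $\Irr(N,\fd)$ for a datum $\fd$ with group $H$. In type (C) its restrictions to both factors have depth less than $r$. In type (W) its restriction to $D$ has depth $r$, and its restriction to $D'$ has depth less than $r$.
\end{Lem}

\textit{Proof}. The first paragraph of the proof of Proposition \ref{prop-exhaust} applies to $H$. So $\sigma$ contains a pair $(x,\bar X)$ in which $\bar X$ is nonzero and has closed orbit. The vectors $\bar X_y$ of a datum are of this kind.

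Consider any such pair. If $r\in\bZ$, then $\bar X$ lies in the Lie algebra of a torus, and $\la\bar X,Z_\gamma\ra=\la\bar X,Z_{\gamma'}\ra$. This number vanishes exactly in type (C). If $r\notin\bZ$, the component of $\bar X$ in each factor is either zero or involves both roots, and one component is zero exactly in type (W). In all cases the restriction of $\psi_X$ to the level-$r$ subgroup of a factor is either trivial or given by a nonzero vector with closed orbit. By \cite{MP}, the restriction of $\sigma$ to that factor accordingly has depth less than $r$ or equal to $r$. Here all constituents of the restriction have the same depth, since $H(k)$ preserves the decomposition by depth. \qed

\begin{Prop}\label{prop-induced}
Let $H$ be split of type $\SO_4$, let $\sigma\in\Irr(N,\fd)$ be supercuspidal, and let $\pi$ be its image in $\Irr(G,\fd)$. There is a point $o\in\cY$ such that $\sigma$ is compactly induced from the stabilizer $N_o$, and $\pi$ is compactly induced from $S_oJ_o$.
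\end{Prop}

\textit{Proof}. We first recall that a supercuspidal representation $\tau$ of $\SL_2(k)$ of depth $t$ is the direct sum, over the points $y$ of the tree, of its spaces of $\SL_2(k)_{y,t+}$-fixed vectors. Indeed, by \cite[\S\S11--15]{BH}, $\tau$ occurs in a representation of $\GL_2(k)$ induced from the stabilizer of a point $y_0$, where the inducing representation is cuspidal of level zero or contains a simple stratum. It is trivial in level $t+$ and has no vector fixed by a root subgroup of level $t$ at $y_0$. For $y\ne y_0$, the group $\SL_2(k)_{y,t+}$ contains such a root subgroup. So the vectors fixed by $\SL_2(k)_{y,t+}$ are spanned by the translates of the inducing space located at $y$.

Let $t,t'$ be the depths of the restrictions of $\sigma$ to the factors $D,D'$. We obtain $\sigma=\bigoplus_o\sigma_o$, where $o$ runs over $\cB(H)$ and $\sigma_o$ is the space of vectors fixed by $D_{o,t+}D'_{o,t'+}$. The group $N$ permutes the summands. So whenever $\sigma_o\neq0$, it is an irreducible representation of $N_o$ that induces $\sigma$.

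Choose $0\neq\xi\in f_y\sigma$ and a point $o$ at which its component $\xi_o$ is nonzero. Let $T$ be a split torus whose apartment contains $y$ and $o$. Then $T(k)_r$ acts on $\xi_o$ by $\psi_X$. In type (C), the root subgroups of $H_{o,r}$ fix $\xi_o$, because $t,t'<r$. In type (W) we have $t=r$, and $\xi$ is fixed by $D_{z,r+}$. So $o\in\cY$, the group $D_{z,r}$ acts on $\xi_o$ by $\psi_X$, and $D'_{o,r}$ fixes $\xi_o$. In both cases $f_o\xi_o=\xi_o$.

Let $w$ be a chamber with $o$ in its closure. Then $f_w\sigma_o\neq0$, so there is an idempotent $\epsilon\in f_w\cH(N_o)f_w$ with $\cH(N)\epsilon\simeq\sigma$. Its support lies in $S_o$. Since $J_w\subset J_o$, the idempotent $\Phi(\epsilon)$ is supported on the group $S_oJ_o$. Hence $\pi=\cH(G)\Phi(\epsilon)$ is compactly induced from the representation $\cH(S_oJ_o)\Phi(\epsilon)$. \qed

\section{Stable vectors of arbitrary depth}\label{sec-stable}

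\subsection{Regular centralizers}

Let $E=E_\alpha+E_\beta$. In characteristic two the centralizer of an element of $E+\ft$ can be noncommutative, because the element $-1$ of the Weyl group acts trivially on $\ft$. We need to control this over rings with nilpotents. The first statement below is also contained in \cite{YZ}.

\begin{Lem}\label{lem-flat}
The following morphisms of $\bZ_{(2)}$-schemes are flat:
\begin{align*}
\mu&:B\times\ft\to\fb,&(b,h)&\mapsto\Ad(b)(E+h),\\
\nu&:U^-\times\ft\to E+\fb^-,&(n,h)&\mapsto\Ad(n)(E+h).
\end{align*}
\end{Lem}

\textit{Proof}. Sources and targets are smooth. So it suffices to show that the nonempty geometric fibers have dimension at most $2$ and $0$, respectively. In a fiber of $\mu$ the element $h$ is fixed. In a fiber of $\nu$ it is fixed up to the Weyl group, since the semisimple part of $E+h$ is conjugate to $h$. So we must show that the centralizers of $E+h$ in $B$ and $U^-$ have dimension at most $2$ and $0$. For $c\ne0$, the element $E+ch$ is $T_0$-conjugate to a multiple of $E+h$. By semicontinuity it is therefore enough to take $h=0$ in characteristic two.

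The map $\ad E$ from height $i$ to height $i+1$ is surjective for $i=1,3,4$. The missing direction is supplied by
\begin{equation*}
\Ad(u_\beta(c)u_\alpha(c))E\equiv E+c^2E_{2\alpha+\beta}
\end{equation*}
modulo terms of height at least $4$. So the $B$-orbit of $E$ is dense in $\fu$, and the centralizer of $E$ in $B$ has dimension $2$.

If $E\in\Ad(uw)\fb$ with $u\in U$, then $w^{-1}\alpha$ and $w^{-1}\beta$ are positive. Thus $B$ is the only Borel subgroup whose Lie algebra contains $E$, and the centralizer of $E$ in $U^-$ has only one point. \qed

\begin{Prop}\label{prop-centralizer}
Let $A$ be a local $\bZ_{(2)}$-algebra, let $h\in\ft(A)$, and let $C$ be the centralizer of $E+h$ in $G(A)$. Put $C_0=C\cap B(A)$.
\begin{enumerate}
\item[1.] The group $C_0$ is commutative.
\item[2.] We have $C_0=C\cap B'(A)$ for every Borel subgroup $B'$ over $A$ whose Lie algebra contains $E+h$. In particular $C_0$ is normal in $C$.
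\item[3.] The quotient $C/C_0$ is an elementary abelian $2$-group.
\end{enumerate}
\end{Prop}

\textit{Proof}. The centralizers of the elements $E+h$ in $B$ form the group scheme $\cJ=\mu^{-1}(E+\ft)$ over $\ft$. It is flat and its generic fiber is a torus, so it is commutative.

The scheme $\mathcal N=\nu^{-1}(E+\ft)$ classifies triples $(n,h',h)$ with $\Ad(n)(E+h')=E+h$. It is flat over the integral scheme $\ft$, by the map $h$. The closed subschemes $\cJ_h$ and $n\cJ_{h'}n^{-1}$ of $G\times\mathcal N$ are flat over $\mathcal N$, and hence over $\ft$. Over the generic point of $\ft$ both are the full centralizer of $E+h$. So they are equal.

Now let $B'$ be as in the second statement. By Lemma \ref{lem-opposite} over the residue field of $A$, we have $B'=nBn^{-1}$ with $n\in U^-(A)$. Then $\Ad(n^{-1})(E+h)$ lies in $(E+\fb^-)\cap\fb$, so it equals $E+h'$ for some $h'\in\ft(A)$. Thus $C\cap B'(A)=n\cJ_{h'}(A)n^{-1}=C_0$.

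In the same way, any $g\in C$ can be written as $nb$ with $n\in U^-(A)$ and $b\in B(A)$. The element $\Ad(n^{-1})(E+h)=\Ad(b)(E+h)$ lies in both $E+\fb^-$ and $h+\fu$, so it equals $E+h$. Hence $C/C_0\simeq C\cap U^-(A)$.

Let $U_i^-$ be the subgroup generated by the roots of height at most $-i$. If $n\in C\cap U^-_i(A)$, then the component of $n$ in height $-i$ is killed by $\ad E$. This map is injective over $A$ for $i=1,2,4,5$, and for $i=3$ it is multiplication by $\pm2$. So $C\cap U^-(A)\subset U_3^-(A)$, and the component in height $-3$ embeds this group in $\{a\in A\mid 2a=0\}$. \qed

\subsection{Construction of the representations}

Suppose that $X\in\fg_{x,-r}$ has stable image and that $r$ has denominator $m\in\{2,6\}$. By Proposition \ref{prop-stable}, all jumps of the filtrations at $x$ lie in $\frac1m\bZ$, while $s$ does not. Put $s'=s+\frac1{2m}$. Then
\begin{equation*}
G_{x,s}=G_{x,s+}=G_{x,s'},\qquad\fg_{x,-s}=\fg_{x,s'-r},\qquad G_{x,r+}=G_{x,2s'}.
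\end{equation*}
The character $\psi_X$ of $G_{x,s}$ is equivalent to the coset $X+\fg_{x,-s}$. Let $R_X$ be its stabilizer in $G_x$.

Let $\bar\fo$ be the valuation ring of $\bar k$, and let $\cG$ be the reductive model of $G$ over $\bar\fo$ attached to $x$. Let $I=\{c\in\bar\fo\mid v(c)\ge s'\}$ and $A=\bar\fo/I$, and let $\cG(I)$ be the kernel of $\cG(\bar\fo)\to\cG(A)$. Choose $a\in\bar k$ with $v(a)=r$, so that $aX\in\Lie(\cG)$. Then $G_x\cap\cG(I)=G_{x,s}$, and $R_X$ consists of the elements of $G_x$ that centralize $aX$ modulo $I$.

Choose a Borel subgroup over $\bar k$ whose Lie algebra contains $X$. It extends to a Borel subgroup $B'$ of $\cG$, since the flag variety is proper. Define
\begin{equation*}
P_X=R_X\cap B'(\bar\fo)\,\cG(I).
\end{equation*}

\begin{Prop}\label{prop-polar}
The group $P_X$ depends only on $X+\fg_{x,-s}$. It is normal in $R_X$, the quotient $R_X/P_X$ is an elementary abelian $2$-group, and $P_X/G_{x,s}$ is abelian. Moreover $\psi_X$ is trivial on $[P_X,P_X]$.
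\end{Prop}

\textit{Proof}. By Proposition \ref{prop-stable} we can identify $\cG$ with the Chevalley group so that the image of $aX$ in $\fg(\bar\resk)$ lies in $E+\fb^-$. By Lemma \ref{lem-opposite} we can then conjugate by $U^-(\bar\fo)$ so that $B'=B$. Now $aX\in\fb(\bar\fo)$, and its reduction lies in $E+\ft$. By Lemma \ref{lem-flat}, the scheme $\mu^{-1}(aX)$ is flat and finitely presented over $\bar\fo$, with nonempty special fiber. Since $\bar k$ is algebraically closed, it has an $\bar\fo$-point. So we may assume $aX=E+h$. All statements but the last now follow from Proposition \ref{prop-centralizer}.

Pairing with $aX$ gives a homomorphism
\begin{equation*}
\ell:\cG(I)\to\Lie(\cG)\otimes I/I^2\to I/I^2 .
\end{equation*}
Since $2s'>r$, the character $\psi_X$ is trivial on $G_{x,s}\cap\ker\ell$. Let $\tilde C\subset\cG(\bar\fo)$ be the group of elements that centralize $aX$ modulo $I$. Then $\ell$ is invariant under conjugation by $\tilde C$, so $\cG(I)/\ker\ell$ is central in $\tilde C/\ker\ell$.

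Let $g_1,g_2\in P_X$, and write $g_i\in b_i\,\cG(I)$ with $b_i\in B(\bar\fo)\cap\tilde C$. Then $[g_1,g_2]\equiv[b_1,b_2]$ modulo $\ker\ell$. The commutator $[b_1,b_2]$ lies in $U(\bar\fo)$, and it lies in $\cG(I)$ by the first part of Proposition \ref{prop-centralizer}. But $\ell$ vanishes on $U(\bar\fo)\cap\cG(I)$, because $\fb$ is orthogonal to $\fu$. Hence $\psi_X([g_1,g_2])=1$. \qed

So $\psi_X$ extends to a character $\theta$ of $P_X$, and every irreducible representation of $P_X$ containing $\psi_X$ is such a character. Let $R_\theta$ be the stabilizer of $\theta$ in $R_X$. The formula $\theta([g,g'])$ defines an alternating pairing on the $\mathbb F_2$-vector space $R_\theta/P_X$, with radical $Z_\theta/P_X$. For each character $\zeta$ of $Z_\theta$ extending $\theta$, the group $R_\theta$ has a unique irreducible representation $\tau_\zeta$ containing $\zeta$. It has dimension $[R_\theta:Z_\theta]^{1/2}$.

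\begin{Thm}\label{thm-stable}
For every stable input, the representation
\begin{equation*}
\pi(x,X,\theta,\zeta)=\ind_{R_\theta}^{G(k)}\tau_\zeta
\end{equation*}
is irreducible and supercuspidal, with formal degree $[R_\theta:Z_\theta]^{1/2}/\vol(R_\theta)$. Two stable inputs give isomorphic representations if and only if they are conjugate under $G(k)$. Every representation in case 2 of Proposition \ref{prop-exhaust} arises in this way.
\end{Thm}

\textit{Proof}. Consider pairs $(x,\rho)$, where $\rho$ is an irreducible representation of $G_x$ containing a stable vector of $\sV_x$. All characters of $G_{x,r}$ in $\rho$ are conjugate, so all come from stable vectors. By Lemma \ref{lem-stable-int}, an element intertwining $(x,\rho)$ with $(x',\rho')$ carries one point to the other, and so conjugates the two pairs. Hence compact induction is a bijection from conjugacy classes of such pairs to irreducible representations of $G(k)$ containing a stable vector of depth $r$, and these are supercuspidal.

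It remains to list the $\rho$. The normal subgroup $G_{x,s}$ is abelian modulo $G_{x,r+}$. By Clifford theory, $\rho$ determines the $G_x$-orbit of a character $\psi_X$, and is induced from a unique irreducible representation of $R_X$ containing $\psi_X$. Apply Clifford theory again, to the normal subgroup $P_X$. By Proposition \ref{prop-polar}, this representation of $R_X$ determines the orbit of a character $\theta$, and is induced from a unique irreducible representation of $R_\theta$ containing $\theta$. The latter is $\tau_\zeta$ for a unique $\zeta$. Conversely, each step of induction preserves irreducibility. \qed

\section{The classification}\label{sec-class}

\textit{Proof of Theorem \ref{thm-main}}. Let $\pi$ be supercuspidal of depth $r$. If $\pi$ is in case 2 of Proposition \ref{prop-exhaust}, it is described by Theorem \ref{thm-stable}. This gives the third family. Otherwise $\pi\in\Irr(G,\fd)$, and $\fd$ is unique up to conjugacy by Proposition \ref{prop-int}. Two data with the same group $H$ are conjugate under $G(k)$ if and only if they are conjugate under $N$. By the same proposition, the sets $\Irr(N,\fd)$ for distinct $N$-classes are disjoint.

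If $\fd$ has type (T), then $H$ is elliptic by Lemma \ref{lem-isotropic}. The sets $\Irr(N,\fd)$ partition the generic representations of $N$ of depth $r$, so Proposition \ref{prop-compact} gives the first family. Here $\dim\fm=12$.

If $\fd$ has type (C) or (W), we may take $H=H_Q$. By Lemma \ref{lem-singular}, the sets $\Irr(N,\fd)$ partition the singular representations of $H_Q(k)$ of depth $r$. The second family is then given by Proposition \ref{prop-compact} if $Q$ is a division algebra, and by Theorem \ref{thm-hecke} and Proposition \ref{prop-induced} if $Q$ is split. Here $\dim\fm=8$. \qed

Recall from \cite{RY} that an irreducible representation is epipelagic if, for some $x$, its depth is the first positive jump $r(x)$ at $x$ and it has a nonzero vector fixed by $G_{x,r(x)+}$. The representations constructed in \cite{RY} are those in our third family with $r=\frac12$ or $\frac16$, and those in our first family with $r=\frac13$. The second family gives others, analogous to the examples found by Fam for $G_2$ when $p=3$ (\cite{Fam}).

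\begin{Cor}
For every $k$ of residue characteristic two, $G_2(k)$ has epipelagic supercuspidal representations of depth $\frac12$ that contain no stable vector.
\end{Cor}

\textit{Proof}. Let $Q$ be the division algebra, and let $x$ be the unique point of $\cB(H_Q)$. Then $\gamma(x)$ and $\gamma'(x)$ lie in $\frac12+\bZ$. So all roots take values in $\frac12\bZ$, and $r(x)=\frac12$. Frobenius exchanges the two root lines in $\Lie(D)_{x,-1/2}/\Lie(D)_{x,(-1/2)+}$, so every nonzero rational vector there defines a datum of type (W). The result follows from Propositions \ref{prop-compact} and \ref{prop-exhaust}. \qed

\begin{remark}
We expect the second bijection of Theorem \ref{thm-main} to agree, up to a twist, with the transfer attached to $\SO_4(\bC)\subset G_2(\bC)$. The factor $q^{4r}$ is the one predicted by the formal degree conjecture of \cite{HII}, provided that the parameter has all slopes equal to $r$ on the eight-dimensional quotient $\fg_2/\mathfrak{so}_4$. We have not proved this compatibility.
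\end{remark}

\end{document}
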